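\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Haus}{\mathcal{H}^d}
\newcommand{\weak}{\mathcal{S}_{\mathrm{weak}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textbf{#1}}\ }

\title[$L^2$-stability for Curved Shock Fronts]{Weak-Strong Uniqueness \& $L^2$-stability for Curved Shock Fronts of Variational Wave Equations}
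\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study curved shock fronts of quasilinear wave equations which derive from a Lagrangian, in two or more space dimensions. We show that a Lax front is $L^2$-stable among nearby entropy solutions if and only if it verifies Majda's uniform Lopatinskii condition. The entropy solutions are merely bounded, with strong traces on their own front, and may contain any number of further shocks. As a consequence, a uniformly stable front is unique and H\"older stable among the admissible $BV$ solutions whose values stay near its own. This covers smooth compressive shock fronts of any strength in potential flow. The proof is a weighted relative entropy estimate in which the two sides of the front are measured with different energy-momentum currents.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction \& main results}
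We consider a quasilinear wave equation in $d\geq 2$ space dimensions:
\begin{equation}\label{eq}
\dv A(\partial\phi)=f,\qquad A=DL,
\end{equation}
where $z=(t,x)\in\R^{1+d}$, the unknown $\phi$ is a real Lipschitz function, $\partial$ and $\dv$ are the space-time gradient and divergence, and $f$ is a bounded source. The Lagrangian $L$ is smooth on an open set $\U$ of covectors. Written for $P=\partial\phi$, equation \eqref{eq} is a system of $d+1$ balance laws. We assume that it is hyperbolic: for each $P\in\U$, the Hessian $g_P=D^2L(P)$ has signature $(+,-,\dots,-)$, and $g_P(dt,dt)>0$. The future cones of covectors and of vectors are:
\[
\Gamma^*(P)=\{\omega\,|\,g_P(\omega,\omega)>0,\ g_P(\omega,dt)>0\},\qquad \Gamma(P)=g_P\Gamma^*(P).
\]
They are open and convex, and $X\cdot\omega>0$ for $X\in\Gamma(P)$, $\omega\in\Gamma^*(P)$. The main example is compressible potential flow:
\begin{equation}\label{pf}
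\rho_t+\nabla\cdot(\rho\nabla\phi)=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+h(\rho)=0,\qquad \rho h'(\rho)=p'(\rho)=c(\rho)^2,
\end{equation}
for which $L$ is the pressure $p$.

Each constant vector $X$ defines an energy current:
\[
T_X(P)=(X\cdot P)A(P)-L(P)X.
\]
We say that $\phi$ is entropic in an open set $\Omega$ if, for every open $O\subset\Omega$ and every constant $X$ such that $X\in\Gamma(P)$ almost everywhere in $O$:
\begin{equation}\label{entropic}
\dv T_X(P)\leq (X\cdot P)f\quad\text{in }\mathcal D'(O).
\end{equation}
Smooth solutions verify \eqref{entropic} with equality. For \eqref{pf}, it is the energy inequality in each Galilean frame in which the flow is locally subsonic.

\begin{notation}
We write $L(P|Q)=L(P)-L(Q)-A(Q)\cdot(P-Q)$, $[F]=F(P_+)-F(P_-)$, and $g_\pm=g_{P_\pm}$. Norms are Euclidean.
\end{notation}

\begin{definition}\label{jumps}
A jump is a triple $(P_-,P_+,N)$ with $P_\pm\in\U$ and $|N|=1$, such that $[P]=\kappa N$ for some $\kappa\neq0$, and $N\cdot[A]=0$. The normal $N$ points to the $+$ side. The jump is:
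\begin{enumerate}[label=(\alph*)]
\item admissible if $N\in\overline{\Gamma^*(P_-)}$ and $L(P_+|P_-)\geq0$;
\item a Lax shock if $N\in\Gamma^*(P_-)$ and $g_+(N,N)<0$;
\item uniformly stable if it is a Lax shock and $W:=[A]/\kappa$ belongs to $\Gamma(P_+)$.
\end{enumerate}
\end{definition}

The quantity $L(P_+|P_-)$ is the driving force of Abeyaratne \& Knowles \cite{AK}. Condition (c) is the uniform Lopatinskii condition, as we check in Lemma \ref{lop}.

Dafermos \cite{Da} and DiPerna \cite{Di} proved that Lipschitz solutions of a system with a convex entropy are unique among entropy solutions. In one space dimension, this principle survives the presence of shocks. This was shown by DiPerna \cite{Di} for $2\times2$ systems, and was developed into the theory of $a$-contraction with shifts by Leger \& Vasseur \cite{LV}, Kang \& Vasseur \cite{KV}, and Chen, Krupa, \& Vasseur \cite{CKV}. Texier \& Zumbrun \cite{TZ} related the hypotheses of \cite{LV} to the one-dimensional Lopatinskii condition. The weak solutions in \cite{LV,KV,CKV} have strong traces. Recent constructions of Krupa \cite{Kru} and of Lorent \& Peng \cite{LP} show that uniqueness can fail for bounded solutions which verify only one energy inequality.

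In several dimensions, the picture is different. Majda \cite{Ma} showed that uniformly stable fronts persist for a short time under smooth perturbations, and Majda \& Thomann \cite{MT} did the same for second order wave equations. These results compare a front with other piecewise smooth fronts. Among bounded entropy solutions of the Euler equations, planar shocks are not unique \cite{CDK,KM}. Chen, Cheng, Vasseur, \& Wang \cite{CCVW1,CCVW2} have recently obtained stability results for planar shocks of the Burgers and Euler equations in classes of inviscid limits. For potential flow, Elling \cite{El} carried out the relative entropy method around smooth flows, and conjectured that entropy solutions are unique. Uniqueness of flows with shocks is known in certain classes of steady or self-similar solutions \cite{CY,CFX}. We have not found in the literature a weak-strong uniqueness theorem for a curved shock front of a multi-dimensional system.

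The question we address is whether such a theorem holds for \eqref{eq}, and whether Majda's linear criterion decides the stability of a front against weak solutions. We first describe the strong solutions.

\begin{definition}\label{strong}
A shock front solution in an open set $\mathcal O\subset\R^{1+d}$ is given by functions $\bar\phi_\pm\in C^3(\mathcal O)$ and $r\in C^2(\mathcal O)$ such that, with $\bar P_\pm=\partial\bar\phi_\pm$:
\begin{enumerate}[label=(\alph*)]
\item on $\{\pm r\geq0\}$, $\bar P_\pm\in\U$ and $\dv A(\bar P_\pm)=0$;
\item on $\bar\Sigma=\{r=0\}$, $\bar\phi_+=\bar\phi_-$, $\partial r\neq0$, and $(\bar P_-,\bar P_+,\bar N)$ is a Lax shock, where $\bar N=\partial r/|\partial r|$.
\end{enumerate}
We set $\bar P=\bar P_\pm$ on $\{\pm r>0\}$. The front is uniformly stable if each of the shocks in (b) is.
\end{definition}

Beyond the front, $\bar\phi_\pm$ are arbitrary $C^3$ extensions, which need not solve the equation. Our estimates are local, and take place in truncated cones of slope $\Lambda$:
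\[
\cone=\{t_0<t<t_1,\ |x-x_0|<R-\Lambda(t-t_0)\},\qquad \Lambda(t_1-t_0)<R.
\]
We write $\cone_t$ for the slice at time $t$, and $\cone_{t_0}$ for the base. A superscript $t$ denotes the part of a set which lies before time $t$. A bounded function has strong traces on a Lipschitz hypersurface if it has one-sided approximate limits at $\Haus$-almost every point of it. Next, we describe the weak solutions.

\begin{definition}\label{weakclass}
The class $\weak(\cone)$ consists of the Lipschitz weak solutions $\phi$ of \eqref{eq} in $\cone$, with $f\in L^\infty$ and with $P=\partial\phi$ valued in a compact subset of $\U$, together with a partition $\cone=\Omega_-\cup\Sigma\cup\Omega_+$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\Omega_\pm$ are open, and $\Sigma$ is a Lipschitz hypersurface of finite area, possibly empty, which has $\Omega_-$ on one side and $\Omega_+$ on the other;
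\item $P$ has strong traces $P_\pm$ on $\Sigma$, and the unit normal $N$ pointing into $\Omega_+$ verifies $N\in\overline{\Gamma^*(P_-)}$ almost everywhere;
\item $\phi$ is entropic in $\Omega_-$ and in $\Omega_+$;
\item $P$ and the indicator function of $\Omega_+$ have strong traces on the base.
\end{enumerate}
\end{definition}

No regularity is asked of $P$ inside $\Omega_\pm$. We compare each side of the weak solution with the same side of the strong one. On $\Omega_\pm$, set:
\[
\xi=P-\bar P_\pm,\qquad \varrho=\max(\mp r,0).
\]
Thus $\varrho=|r|$ between the two fronts, and $\varrho=0$ elsewhere. We say that $\phi$ is $\eps$-close to $\bar\phi$ if $|\xi|\leq\eps$ and $\varrho\leq\eps$ almost everywhere. The traces of $\xi$ on $\Sigma$ are denoted $\xi_\pm$, and our pseudo-distance is:
\[
\E(t)=\int_{\cone_t}\bigl(|\xi|^2+\varrho\bigr)\,dx.
\]

\begin{definition}\label{stable}
A shock front solution is $L^2$-stable if, for every compact $K\subset\mathcal O$, there are $\eps,\Lambda,C>0$ with the following property. For every cone $\cone\subset K$ of slope $\Lambda$, every $\phi\in\weak(\cone)$ which is $\eps$-close to $\bar\phi$, and almost every $t\in(t_0,t_1)$:
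\begin{equation}\label{main}
\E(t)+\int_{\Sigma^t}\bigl(|\xi_+|^2+|\xi_-|^2+|N-\bar N|^2+r^2\bigr)\,d\Haus\leq C\Bigl(\E(t_0)+\|f\|_{L^2(\cone)}^2\Bigr).
\end{equation}
\end{definition}

Inequality \eqref{main} controls the solution, its traces, and the front up to its normal. It is the nonlinear counterpart, for weak solutions, of Majda's basic linear estimate. Our first main theorem is the following.

\begin{theorem}\label{thmsuff}
Every uniformly stable shock front solution of \eqref{eq} is $L^2$-stable.
\end{theorem}

As a corollary, we obtain weak-strong uniqueness, and stability without any shift.

\begin{corollary}\label{holder}
Let $\bar\phi$ be uniformly stable, let $K$, $\cone$, $\phi$ be as in Definition \ref{stable} with $\eps$ small enough, and let $f=0$. Then, for almost every $t$:
\begin{equation}\label{half}
\|P(t)-\bar P(t)\|_{L^2(\cone_t)}\leq C\|P(t_0)-\bar P(t_0)\|_{L^2(\cone_{t_0})}^{1/2}.
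\end{equation}
In particular, if the initial values agree, then $P=\bar P$ in $\cone$.
\end{corollary}

The second main theorem shows that the hypothesis of Theorem \ref{thmsuff} is the right one.

\begin{theorem}\label{thmnec}
Every $L^2$-stable shock front solution of \eqref{eq} is uniformly stable.
\end{theorem}

For $BV$ solutions, the front and its traces do not have to be assumed. We say that a $BV$ solution is admissible if $\Haus$-almost every one of its jumps is admissible for one of the two orientations.

\begin{theorem}\label{thmbv}
Let $\bar\phi$ be a uniformly stable shock front solution, and $K\subset\mathcal O$ a compact set. There exist $\eps,\Lambda,C>0$ such that the following holds in every cone $\cone\subset K$ of slope $\Lambda$. Let $\phi$ be an admissible weak solution of \eqref{eq} with $f=0$ and $P\in BV(\cone)$. Assume that at almost every point:
\begin{equation}\label{alt}
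\bigl(r\geq-\eps\ \text{ and }\ |P-\bar P_+|\leq\eps\bigr)\quad\text{or}\quad\bigl(r\leq\eps\ \text{ and }\ |P-\bar P_-|\leq\eps\bigr).
\end{equation}
Then \eqref{half} holds. In particular, $\bar P$ is the only such solution with its initial value.
\end{theorem}

No bound is needed on the total variation, or on the expansive part of $\partial P$. In gas dynamics, uniform stability is automatic, as is known for \eqref{pf} from \cite{MT}. This gives our last result.

\begin{corollary}\label{gas}
Theorems \ref{thmsuff} and \ref{thmbv} apply to every shock front solution of potential flow \eqref{pf} with $p'>0$, and of relativistic potential flow with sound speed $0<c\leq1$. If moreover $(\rho c)'>0$ in \eqref{pf}, then admissible jumps, Lax shocks, and compressive jumps are the same.
\end{corollary}

\begin{remark}
Three limitations should be kept in mind. Firstly, $\eps$-closeness is a hypothesis on the weak solution, and $\eps$ depends on the strength of the front. We do not prove Elling's conjecture. (For a solution with the same data which is uniformly continuous on each side of a front issuing from $\bar\Sigma$, closeness is automatic near the base.) Secondly, our argument needs the traces in Definition \ref{weakclass}(b). Thirdly, Theorem \ref{thmnec} concerns the estimate \eqref{main}, source term included. It does not assert non-uniqueness.
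\end{remark}

The proof of Theorem \ref{thmsuff} combines several known ideas. From \cite{Di,LV,KV} we take the use of a discontinuity of the weak solution as a shift, and the use of a weight. Timelike multipliers adapted to an oblique boundary condition are classical for smooth solutions (see \cite{Mi}, and \cite{LWY,FHXX,GR} for shocks). The term $\varrho$ is similar to the weighted volume error of Fischer \& Hensel \cite{FH}. The point here is that such a multiplier can be made to act on weak solutions. The multiplier which makes the front dissipative overtakes the front, so its energy inequality is false across an admissible shock of positive driving force. We use it only behind the front of the weak solution, and treat that front by the Rankine-Hugoniot conditions alone.

The paper is organized in the following way. Section \ref{secsuff} contains the proofs of Theorem \ref{thmsuff} and Corollary \ref{holder}. Theorem \ref{thmnec} is proved in Section \ref{secnec}. In Section \ref{secbv} we treat $BV$ solutions and gas dynamics. Appendix \ref{app} shows that a Lax shock need not be uniformly stable.

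\section{Dissipation at a uniformly stable front}\label{secsuff}
\subsection{Outline of the proof of Theorem \ref{thmsuff}}
We fix a uniformly stable shock front solution, and a compact set $K\subset\mathcal O$. In this section, the constants $c,C>0$ depend only on $L$, $\bar\phi_\pm$, $r$, and $K$. Throughout, $\cone\subset K$, and $\phi\in\weak(\cone)$ is $\eps$-close to $\bar\phi$, with $\eps$ small. The role of the relative entropy and its flux is played by the relative current:
\begin{equation}\label{J}
J_X(P|Q)=\bigl(X\cdot(P-Q)\bigr)\bigl(A(P)-A(Q)\bigr)-L(P|Q)X.
\end{equation}
It is linear in $X$, and quadratically small in $P-Q$. The first proposition controls its divergence away from $\Sigma$.

\begin{proposition}\label{bulk}
Let $X$ be a $C^1$ vector field, defined near $K\cap\{\pm r\geq0\}$, with $X\in\Gamma(\bar P_\pm)$. If $\eps$ is small enough, then in $\mathcal D'(\Omega_\pm)$:
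\[
\dv J_X(P|\bar P_\pm)\leq C\bigl(|\xi|^2+\varrho+f^2\bigr).
\]
Here, $C$ and the threshold for $\eps$ also depend on $X$.
\end{proposition}

The second proposition controls the fluxes through $\Sigma$. It is the only place where uniform stability enters.

\begin{proposition}\label{front}
There exist $C^1$ vector fields $X\in\Gamma(\bar P_+)$ near $K\cap\{r\geq0\}$ and $Y\in\Gamma(\bar P_-)$ near $K\cap\{r\leq0\}$, and constants $c_0,C_0>0$, such that for $\eps$ small enough, almost everywhere on $\Sigma$:
\begin{align}
|N-\bar N|&\leq C_0\bigl(|\xi_+|+|\xi_-|+|r|\bigr),\label{normal}\\
N\cdot J_X(P_+|\bar P_+)&\leq -c_0|\xi_+|^2+C_0\bigl(|\xi_-|^2+r^2\bigr),\label{down}\\
N\cdot J_Y(P_-|\bar P_-)&\geq c_0|\xi_-|^2.\label{up}
\end{align}
\end{proposition}

The error $|\xi_-|^2$ in \eqref{down} will be absorbed by giving a large weight to the upstream side. The error $r^2$ will be absorbed by a third current, which lives between the two fronts.

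\subsection{Preliminaries}
\subsubsection{The quadratic part of the relative current}
For $Q\in\U$, a vector $X$, and a covector $\omega$, define the quadratic form:
\[
q_{Q,X,\omega}(\xi)=(X\cdot\xi)\,g_Q(\omega,\xi)-\tfrac12(X\cdot\omega)\,g_Q(\xi,\xi).
\]
By Taylor's formula, locally uniformly in the parameters:
\begin{equation}\label{taylor}
\omega\cdot J_X(Q+\xi|Q)=q_{Q,X,\omega}(\xi)+O(|\xi|^3).
\end{equation}

\begin{lemma}\label{positive}
If $X\in\Gamma(Q)$ and $\omega\in\Gamma^*(Q)$, then $q_{Q,X,\omega}$ is positive definite.
\end{lemma}
\begin{proof}
After multiplying $X$ and $\omega$ by positive numbers, we can choose a basis in which $g_Q=\operatorname{diag}(1,-1,\dots,-1)$, $\omega=(1,0)$, and $X=(1,b)$ with $|b|<1$. For $\xi=(\xi_0,\xi')$, the form equals $\frac12|\xi|^2+\xi_0\,b\cdot\xi'$.
\end{proof}

\subsubsection{The downstream multiplier}
Every jump is a zero of the function:
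\[
G(P_-,P_+)=[P]\cdot[A].
\]
At a jump, its derivatives in $P_+$ and $P_-$ are $\B_+$ and $-\B_-$, where:
\begin{equation}\label{B}
\B_\pm=[A]+g_\pm[P]=\kappa\,(W+g_\pm N).
\end{equation}
Recall that $N\cdot W=0$.

\begin{lemma}\label{multiplier}
Let $(P_-,P_+,N)$ be uniformly stable. There exist $X\in\Gamma(P_+)$ and $c_1,C_1>0$ such that, for every covector $\xi$:
\begin{equation}\label{diss}
q_{P_+,X,N}(\xi)\leq-c_1|\xi|^2+C_1(\B_+\cdot\xi)^2.
\end{equation}
\end{lemma}
\begin{proof}
Take $X=W+\theta g_+N$ with $\theta>0$ small. Then $X\in\Gamma(P_+)$, and $X\cdot N=\theta g_+(N,N)<0$. If $\B_+\cdot\xi=0$, then $g_+(N,\xi)=-W\cdot\xi$, so that:
\[
q_{P_+,X,N}(\xi)=-(1-\theta)(W\cdot\xi)^2+\tfrac\theta2\,|g_+(N,N)|\,g_+(\xi,\xi).
\]
As $W\in\Gamma(P_+)$, the form $g_+$ is negative definite on $\{W\cdot\xi=0\}$. Hence $g_+(\xi,\xi)\leq C(W\cdot\xi)^2-c|\xi|^2$. For small $\theta$, the form $q_{P_+,X,N}$ is therefore negative definite on the kernel of $\B_+$. Compactness of the unit sphere gives \eqref{diss}.
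\end{proof}

\subsubsection{Integration by parts}
\begin{lemma}\label{green}
Let $F=(F^0,F')$ be a bounded vector field in $\cone$, with strong traces on $\Sigma$ and on the base. Suppose that $\dv F\leq k$ in $\Omega_-\cup\Omega_+$, where $k\in L^\infty$. Then, in $\mathcal D'(\cone)$:
\begin{equation}\label{gg}
\dv F\leq k+N\cdot(F_+-F_-)\,\Haus|_\Sigma.
\end{equation}
If moreover $|F'|\leq\Lambda F^0$, then for almost every $t$:
\begin{equation}\label{balance}
\int_{\cone_t}F^0\,dx\leq\int_{\cone_{t_0}}F^0\,dx+\int_{\cone^t}k\,dz+\int_{\Sigma^t}N\cdot(F_+-F_-)\,d\Haus.
\end{equation}
\end{lemma}
\begin{proof}
Work in local Euclidean coordinates $(s,y)$ in which $\Omega_+=\{s>\tau(y)\}$, with $\tau$ Lipschitz. We have:
\[
\frac1\delta\int_0^\delta\bigl|F(\tau(y)\pm s,y)-F_\pm(y)\bigr|\,ds\longrightarrow0\quad\text{in }L^1_{loc}(dy).
\]
Indeed, the average of the left-hand side over a ball of radius $\delta$ centered at $y_0$ tends to zero whenever $y_0$ is a Lebesgue point of $F_\pm$ at which the approximate limits exist. Dominated convergence in $y_0$ gives the claim.

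Let $\zeta\geq0$ be a test function. The function $\zeta\min(1,|s-\tau(y)|/\delta)$ is Lipschitz and vanishes on $\Sigma$, so it can be used to test $\dv F\leq k$. Letting $\delta\to0$ gives \eqref{gg}.

Now test \eqref{gg} with the product of a cutoff in time and the function $\min(1,m/\delta)$, where $m=R-\Lambda(t-t_0)-|x-x_0|$. Since $F\cdot\partial m\leq0$, the lateral term can be discarded. The base is treated as $\Sigma$ was, and \eqref{balance} follows at the Lebesgue points in time.
\end{proof}

Since $P$ is a gradient, the fields $(X\cdot P)Z-(Z\cdot P)X$ are divergence free for all constant vectors $X,Z$. We apply \eqref{gg}, with both signs, to these fields and to $A(P)$. It follows that $[P]$ is parallel to $N$ and $N\cdot[A]=0$ almost everywhere on $\Sigma$. In particular, $G(P_-,P_+)=0$ there.

\subsection{Proof of Theorem \ref{thmsuff}}
We show here that Propositions \ref{bulk} and \ref{front} imply the theorem. Let $X,Y$ be the fields of Proposition \ref{front}.

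\step{Step 1: A current between the two fronts.}
On $\bar\Sigma$ we have $g_+(\bar N,\bar N)<0<g_+(dt,dt)$, so the spatial gradient $\nabla r$ does not vanish. Near $\bar\Sigma\cap K$, define the $C^1$ fields:
\[
V=\Bigl(1,-\frac{r_t\nabla r}{|\nabla r|^2}\Bigr),\qquad Z=\Bigl(0,\frac{\nabla r}{|\nabla r|^2}\Bigr),\qquad\text{so that}\quad V\cdot\partial r=0,\quad Z\cdot\partial r=1.
\]
For a constant $M>0$ to be fixed, let:
\[
H=\varrho\,(V+MrZ).
\]
This field vanishes unless $|r|\leq\eps$. It is locally Lipschitz in each of $\Omega_\pm$, and $H^0=\varrho$. Where $\varrho=\mp r>0$, we compute:
\[
\dv H=\mp\bigl(r\dv V+2Mr+Mr^2\dv Z\bigr).
\]
Therefore:
\begin{equation}\label{Hbulk}
|H|+|\dv H|\leq C(1+M)\varrho\quad\text{in }\Omega_-\cup\Omega_+.
\end{equation}
Across $\Sigma$, the jump of $\varrho$ is $\max(-r,0)-\max(r,0)=-r$. By \eqref{normal}, $|N\cdot V|\leq C(|\xi_+|+|\xi_-|+|r|)$, and $N\cdot Z\geq c$ for small $\eps$. Young's inequality gives:
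\begin{equation}\label{Hjump}
N\cdot(H_+-H_-)=-r\,N\cdot V-Mr^2\,N\cdot Z\leq\frac{c_0}2|\xi_+|^2+|\xi_-|^2+(C-cM)r^2,
\end{equation}
where $c$ and $C$ do not depend on $M$.

\step{Step 2: Fixing the weights.}
For $a>0$, define:
\[
F=\begin{cases}J_X(P|\bar P_+)+H&\text{in }\Omega_+,\\ a\,J_Y(P|\bar P_-)+H&\text{in }\Omega_-.\end{cases}
\]
By \eqref{down}, \eqref{up}, and \eqref{Hjump}:
\[
N\cdot(F_+-F_-)\leq-\frac{c_0}2|\xi_+|^2+(C_0+1-ac_0)|\xi_-|^2+(C_0+C-cM)r^2.
\]
Fix $a$ and $M$ so that the last two coefficients are at most $-1$. Using \eqref{normal} once more, we obtain:
\begin{equation}\label{Fjump}
N\cdot(F_+-F_-)\leq-c\,D,\qquad D:=|\xi_+|^2+|\xi_-|^2+|N-\bar N|^2+r^2.
\end{equation}

\step{Step 3: Proof of \eqref{main}.}
Apply \eqref{taylor} and Lemma \ref{positive} with $\omega=dt$. Together with \eqref{Hbulk}, they show that for small $\eps$:
\[
c\bigl(|\xi|^2+\varrho\bigr)\leq F^0\leq|F|\leq C\bigl(|\xi|^2+\varrho\bigr).
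\]
Fix $\Lambda=C/c$, which does not depend on the cone or on $\phi$. By Proposition \ref{bulk} and \eqref{Hbulk}, $\dv F\leq C(|\xi|^2+\varrho+f^2)$ in $\Omega_\pm$. Then \eqref{balance} and \eqref{Fjump} give:
\[
\E(t)+\int_{\Sigma^t}D\,d\Haus\leq C\Bigl(\E(t_0)+\|f\|^2_{L^2(\cone)}+\int_{t_0}^t\E(s)\,ds\Bigr).
\]
Since $t_1-t_0\leq\operatorname{diam}K$, Gr\"onwall's lemma yields \eqref{main}.\qed

\subsubsection{Proof of Corollary \ref{holder}}
Let $S_t=\{\varrho>0\}\cap\cone_t$. Outside $S_t$, $P-\bar P=\xi$. On $S_t$, we have $c\leq|P-\bar P|\leq C$, because the front has nonzero strength and $\eps$ is small. It follows that:
\[
\E(t_0)\leq C\|P(t_0)-\bar P(t_0)\|^2_{L^2},\qquad\|P(t)-\bar P(t)\|^2_{L^2}\leq\E(t)+C|S_t|.
\]
The part of $\cone_t$ where $|r|\leq\delta$ has measure at most $C\delta$. Hence $|S_t|\leq C\delta+\E(t)/\delta$ for all $\delta>0$, and so $|S_t|\leq C\E(t)^{1/2}$. As $\E$ is bounded, \eqref{half} follows from \eqref{main}.\qed

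\subsection{Proof of Proposition \ref{bulk}}
Write $Q=\bar P_\pm$, and sum over repeated indices. Firstly, let $X$ be a constant vector for which \eqref{entropic} holds in an open set. Expanding \eqref{J}:
\[
J_X(P|Q)=T_X(P)-(X\cdot Q)A(P)-\bigl((X\cdot P)A(Q)-(A(Q)\cdot P)X\bigr)+R_X(Q),
\]
where $R_X(Q)$ does not depend on $P$. Thus $J_X$ is a linear combination of $T_X(P)$, $A(P)$, divergence free fields, and constant fields. The coefficients are smooth functions of $Q$, and the coefficient of $T_X(P)$ is $1$. The product rule gives:
\[
\dv J_X(P|Q)\leq(X\cdot\xi)f+\frac{\partial J_X^\mu}{\partial Q_\nu}\,\partial_\mu Q_\nu.
\]
From \eqref{J}:
\[
\frac{\partial J_X^\mu}{\partial Q_\nu}=-X^\nu\bigl(A(P)-A(Q)\bigr)^\mu-(X\cdot\xi)\,g_Q^{\mu\nu}+(g_Q\xi)^\nu X^\mu.
\]
The matrix $\partial_\mu Q_\nu$ is symmetric, so we find:
\begin{equation}\label{constX}
\dv J_X(P|Q)\leq(X\cdot\xi)\bigl(f-\dv A(Q)\bigr)-X^\nu\partial_\mu Q_\nu\bigl(A(P)-A(Q)-g_Q\xi\bigr)^\mu.
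\end{equation}

Now let $X$ be as in the statement. By compactness, there is $\delta>0$ such that, for small $\eps$, the ball $B(X(z),\delta)$ is contained in $\Gamma(P(z))$ for almost every $z\in\Omega_\pm$. Fix $z_*\in\Omega_\pm$, and choose a basis $X_0,\dots,X_d$ of vectors in $B(X(z_*),\delta/2)$ whose barycenter is $X(z_*)$. Near $z_*$, each $X_k$ belongs to $\Gamma(P)$ almost everywhere, and $X=\sum\theta_kX_k$ with $C^1$ coefficients $\theta_k>0$.

Multiply \eqref{constX} for $X_k$ by $\theta_k$, and sum. Both sides of \eqref{constX} are linear in the vector. So \eqref{constX} holds for the field $X$, with the extra term $\partial_\mu X^\nu J^\mu_{e_\nu}(P|Q)$ on the right, where $(e_\nu)$ is the canonical basis. This term and the last term of \eqref{constX} are $O(|\xi|^2)$.

Finally, $\dv A(\bar P_\pm)$ is of class $C^1$ and vanishes on $\{\pm r\geq0\}$. Hence $|\dv A(Q)|\leq C\varrho$ in $\Omega_\pm$. Young's inequality and $\varrho\leq1$ complete the proof.\qed

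\subsection{Proof of Proposition \ref{front}}
Let $K'\subset\mathcal O$ be a compact neighborhood of $K$.

\step{Step 1: Construction of the fields.}
Take $Y=g_{\bar P_-}dt$. To construct $X$, we attach a constant vector to each point of $K'\cap\{r\geq0\}$. On $\bar\Sigma$ it is the vector of Lemma \ref{multiplier}, and elsewhere it is any vector of $\Gamma(\bar P_+)$. The vector remains in $\Gamma(\bar P_+)$ on a small ball around the point. In the first case, \eqref{diss} also persists at the points of $\bar\Sigma$ in this ball, with $c_1$ halved. In the second case, we take the ball disjoint from $\bar\Sigma$.

Extract a finite cover, and glue the vectors with a partition of unity. The cones are convex, and \eqref{diss} is convex in $X$. We obtain a smooth field $X\in\Gamma(\bar P_+)$ which verifies \eqref{diss} on $\bar\Sigma\cap K'$, with uniform constants.

\step{Step 2: The normal.}
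Let $z\in\Sigma$ be a point where the traces and the normal exist, and where the jump conditions and Definition \ref{weakclass}(b) hold. As $z$ lies in the closure of both $\Omega_\pm$, we have $|r(z)|\leq\eps$. There is $\bar z\in\bar\Sigma\cap K'$ with $|z-\bar z|\leq C|r(z)|$. Set $\beta=|\xi_+|+|\xi_-|+|r|$, so that $\beta\leq3\eps$. Then:
\[
P_+-P_-=\kappa(\bar z)\bar N(\bar z)+O(\beta),\qquad|\kappa(\bar z)|\geq c.
\]
Since $P_+-P_-$ is parallel to $N$, we get $N=\pm\bar N(\bar z)+O(\beta)$. For small $\eps$, $Y(z)\in\Gamma(P_-)$, and so $N\cdot Y(z)\geq0$. The Lax condition gives $\bar N(\bar z)\cdot Y(\bar z)\geq c$. The sign is therefore $+$, and \eqref{normal} follows.

\step{Step 3: The fluxes.}
Denote by $q_+$ and $q_-$ the forms $q_{\bar P_+,X,\bar N}$ and $q_{\bar P_-,Y,\bar N}$ at the point $\bar z$. By \eqref{taylor} and Step 2, at the point $z$:
\begin{align*}
N\cdot J_X(P_+|\bar P_+)&=q_+(\xi_+)+O(\eps|\xi_+|^2),\\
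N\cdot J_Y(P_-|\bar P_-)&=q_-(\xi_-)+O(\eps|\xi_-|^2).
\end{align*}
As $\bar N\in\Gamma^*(\bar P_-)$, Lemma \ref{positive} gives \eqref{up}.

Next, $G(P_-,P_+)=0$. Also $G(\bar P_-(z),\bar P_+(z))=O(|r|)$, because this function vanishes at $\bar z$. Subtracting, and using the mean value theorem:
\[
|\B_+(\bar z)\cdot\xi_+|\leq C\bigl(\eps|\xi_+|+|\xi_-|+|r|\bigr).
\]
We insert this in \eqref{diss}, and find:
\[
N\cdot J_X(P_+|\bar P_+)\leq-(c_1-C\eps)|\xi_+|^2+C\bigl(|\xi_-|^2+r^2\bigr).
\]
This is \eqref{down} for small $\eps$.\qed

\section{Necessity of uniform stability}\label{secnec}
\subsection{Outline of the proof of Theorem \ref{thmnec}}
Let $\bar\phi$ be $L^2$-stable. Fix a point of $\bar\Sigma$, which we take as the origin. In this section $(P_-,P_+,N)$ is the Lax shock at this point, and $\kappa,W,g_\pm,\B_\pm$ refer to it. Let $\eps,\Lambda$ be given by Definition \ref{stable} for a closed ball centered at the origin. We set:
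\[
\ell(z)=N\cdot z,\qquad\Pi=\{\ell=0\},\qquad\cone(R)=\Bigl\{0<t<\frac R{2\Lambda},\ |x|<R-\Lambda t\Bigr\}.
\]
The first step is to blow up \eqref{main}, which gives a scale invariant estimate for the linearized problem.

\begin{proposition}\label{linear}
There exists $C>0$ such that the following holds. Let $\psi_\pm$ be smooth complex functions on $\R^{1+d}$ verifying:
\begin{equation}\label{lin}
g_\pm^{\mu\nu}\partial_\mu\partial_\nu\psi_\pm=0\quad\text{in }\R^{1+d},\qquad\B_+\cdot\partial\psi_+=\B_-\cdot\partial\psi_-\quad\text{on }\Pi.
\end{equation}
Then, for every $R>0$:
\begin{equation}\label{linest}
\int_{\Pi\cap\cone(R)}|\partial\psi_+|^2\,d\Haus\leq C\sum_\pm\int_{\{t=0,\ |x|<R,\ \pm\ell>0\}}|\partial\psi_\pm|^2\,dx.
\end{equation}
\end{proposition}

The second step, in the manner of Kreiss \cite{Kr}, is to test \eqref{linest} on exponential solutions.

\subsection{Preliminaries}
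The plane spanned by $dt$ and $N$ is Lorentzian for $g_+$. Let $\sigma=|g_+(N,N)|^{1/2}$. Choose a $g_+$-orthonormal basis of covectors $\omega_0,\dots,\omega_d$, such that $\omega_1=N/\sigma$ and $\omega_0\in\Gamma^*(P_+)$ lies in this plane. Then:
\[
dt=b_0\omega_0+b_1\omega_1,\qquad b_0>|b_1|.
\]
For $\gamma=\re\tau>0$ and $\eta=(\eta_2,\dots,\eta_d)\in\R^{d-1}$, let $\mu=\sqrt{\tau^2+|\eta|^2}$ be the root with positive real part. Define:
\[
\zeta=\tau\omega_0-\mu\omega_1+i\sum_{j\geq2}\eta_j\omega_j,\qquad\text{so that }g_+(\zeta,\zeta)=0.
\]
From $\re\mu\im\mu=\gamma\im\tau$ and $\re\mu^2\geq\re\tau^2$, we see that $\re\mu\geq\gamma$. Since:
\[
\re\zeta=\frac\gamma{b_0}\,dt-\Bigl(\re\mu+\frac{\gamma b_1}{b_0}\Bigr)\omega_1,
\]
it follows that:
\begin{equation}\label{modulus}
|e^{\zeta\cdot z}|=e^{\gamma t/b_0}\ \text{ on }\Pi,\qquad|e^{\zeta\cdot z}|\leq1\ \text{ on }\{t=0,\ \ell>0\}.
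\end{equation}
Set $\alpha=W\cdot\omega_0/\sigma$, and $\beta_j=W\cdot\omega_j/\sigma$ for $j\geq2$. As $W\cdot\omega_1=0$, the shock is uniformly stable exactly when $\alpha>|\beta|$. By \eqref{B}:
\begin{equation}\label{Delta}
\B_+\cdot\zeta=\kappa\sigma\,\Delta(\tau,\eta),\qquad\Delta(\tau,\eta)=\mu+\alpha\tau+i\beta\cdot\eta.
\end{equation}
The function $\Delta$ is the Lopatinskii determinant. It extends continuously to $\re\tau\geq0$. For $\tau=is$ with $|s|\geq|\eta|$, the extension has $\mu=i\operatorname{sgn}(s)\sqrt{s^2-|\eta|^2}$. The next lemma is classical for the oblique derivative problem (cf. \cite{Mi}), and we include its short proof.

\begin{lemma}\label{lop}
If $\alpha>|\beta|$, then $\Delta(\tau,\eta)\neq0$ for all $(\tau,\eta)\neq0$ with $\re\tau\geq0$. If $\alpha\leq|\beta|$, then $\Delta$ has a zero with $\re\tau>0$, or a zero with $\tau=i$ and $|\eta|\leq1$.
\end{lemma}
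\begin{proof}
Let $\alpha>|\beta|$. Then $\re\Delta>0$, unless $\tau=is$ with $|s|\geq|\eta|$. In that case $s\im\Delta\geq\alpha s^2-|\beta||\eta||s|>0$.

Let $\alpha\leq|\beta|$. On the ball $|\eta|\leq1$, we have:
\[
-i\Delta(i,\eta)=\sqrt{1-|\eta|^2}+\alpha+\beta\cdot\eta.
\]
This function takes every value between $\alpha-|\beta|$ and $\alpha+\sqrt{1+|\beta|^2}$. So it has a zero, unless $\alpha<-\sqrt{1+|\beta|^2}$. In the latter case, take $|\eta|=1$ with $\beta\cdot\eta=|\beta|$, and:
\[
\tau=\frac{\sqrt{\alpha^2-1-|\beta|^2}-i\alpha|\beta|}{\alpha^2-1}.
\]
Then $\re\tau>0$ and $(\alpha\tau+i|\beta|)^2=\tau^2+1$. The number $-(\alpha\tau+i|\beta|)$ has positive real part, so it equals $\mu$, and $\Delta=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmnec}}
Assume that $\alpha\leq|\beta|$, and take $\psi_+=e^{\zeta\cdot z}$. The hyperplane $\Pi$ passes through the origin, and differs from $\{t=0\}$. By scaling, $\Pi\cap\cone(R)$ contains a set of area at least $cR^d$ on which $t\geq cR$. By \eqref{modulus}, the left-hand side of \eqref{linest} is at least $c|\zeta|^2R^de^{c\gamma R}$. The contribution of $\psi_+$ to the right-hand side is at most $C|\zeta|^2R^d$. We distinguish the two cases of Lemma \ref{lop}.

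\smallskip\noindent\underline{Case 1:} $\Delta$ has a zero with $\gamma>0$. At this zero, \eqref{lin} holds with $\psi_-=0$. Letting $R\to\infty$ in \eqref{linest} gives a contradiction.

\smallskip\noindent\underline{Case 2:} $\Delta(i,\eta)=0$. Take $\tau=\gamma+i$ with $\gamma>0$ small. Then $\Delta\to0$ as $\gamma\to0$, while $|\zeta|$ stays bounded above and below. The covector:
\[
\zeta'=\frac\tau{b_0}\,dt+i\sum_{j\geq2}\eta_j\omega_j
\]
agrees with $\zeta$ on $\Pi$. Let $m_1,m_2$ be the roots of $m\mapsto g_-(\zeta'+mN,\zeta'+mN)$. At $\gamma=0$, the covector $\zeta'/i$ is real and not parallel to $N$. As $N\in\Gamma^*(P_-)$, the two roots are then distinct and purely imaginary. For small $\gamma$, they stay bounded and separated, and $|\re m_{1,2}|\leq C\gamma$. Define:
\[
\psi_-=\frac{\sigma\Delta}{g_-(N,N)}\;e^{\zeta'\cdot z}\;\frac{e^{m_1\ell}-e^{m_2\ell}}{m_1-m_2}.
\]
This function solves the upstream equation. On $\Pi$ it vanishes, and its gradient is parallel to $N$. Since $\B_-\cdot N=\kappa g_-(N,N)$, we get $\B_-\cdot\partial\psi_-=\kappa\sigma\Delta e^{\zeta\cdot z}$ there. By \eqref{Delta}, the pair $\psi_\pm$ verifies \eqref{lin}.

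At $t=0$, we have $|\partial\psi_-|\leq C|\Delta|e^{C\gamma|x|}$. Fix $S>0$, and apply \eqref{linest} with $R=S/\gamma$:
\[
e^{cS}\leq C\bigl(1+|\Delta|^2e^{CS}\bigr).
\]
Letting $\gamma\to0$, and then $S\to\infty$, gives a contradiction.

Thus $\alpha>|\beta|$ at every point of $\bar\Sigma$.\qed

\subsection{Proof of Proposition \ref{linear}}
By separating real and imaginary parts, we may assume that $\psi_\pm$ are real. Fix $R$. In this proof, the symbols $O$ and $o$ refer to the limit $\delta\to0$, and may depend on $R$ and $\psi_\pm$.

\step{Step 1: A front which verifies the exact jump conditions.}
On a ball containing the closure of $\cone(R)$, let:
\[
\phi_-^\delta=P_-\cdot z+\delta\psi_-,\qquad w_\delta=\kappa\ell+\delta(\psi_+-\psi_-).
\]
Consider the following equation for a number $k$:
\[
G\bigl(\partial\phi^\delta_-,\ \partial\phi^\delta_-+(1+k)\partial w_\delta\bigr)=0.
\]
It holds at $\delta=k=0$, where its derivative in $k$ is $\B_+\cdot[P]=\kappa^2g_+(N,N)\neq0$. So it has a solution $k_\delta(z)$ which is smooth in $(\delta,z)$, with $k_0=0$ and:
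\[
\partial_\delta k_\delta\big|_{\delta=0}=-\frac{\B_+\cdot\partial\psi_+-\B_-\cdot\partial\psi_-}{\kappa^2g_+(N,N)}.
\]
By \eqref{lin} this function vanishes on $\Pi$, so it equals $\ell m$ for a smooth function $m$. Then $\tilde k_\delta=k_\delta-\delta m w_\delta/\kappa$ is $O(\delta^2)$ in $C^2$, and it coincides with $k_\delta$ on $\{w_\delta=0\}$. Define:
\[
\phi^\delta_+=\phi^\delta_-+(1+\tilde k_\delta)w_\delta,\qquad\phi^\delta=\phi^\delta_\pm\ \text{ on }\ \Omega^\delta_\pm=\{\pm\kappa w_\delta>0\}.
\]
We have $\phi^\delta_+=P_+\cdot z+\delta\psi_++O(\delta^2)$ in $C^2$. The function $\phi^\delta$ is continuous across the smooth surface $\{w_\delta=0\}$, and $G=0$ on this surface. So its jumps verify the Rankine-Hugoniot conditions exactly. They are Lax shocks, by continuity.

On $\Omega^\delta_\pm$, set $f_\delta=\dv A(\partial\phi_\pm^\delta)$. By \eqref{lin}, $f_\delta=O(\delta^2)$. On each side, \eqref{entropic} holds with equality. Thus $\phi^\delta\in\weak(\cone(R))$, with source $f_\delta$.

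\step{Step 2: Rescaling.}
Let $\lambda=\delta^{3/2}$. The function $\phi(z)=\lambda\phi^\delta(z/\lambda)$ belongs to $\weak(\cone(\lambda R))$, with source $f(z)=\lambda^{-1}f_\delta(z/\lambda)$. On this cone, $\bar P_\pm=P_\pm+O(\lambda)$ and $r=O(\lambda)$. Hence $\phi$ is $\eps$-close to $\bar\phi$ for small $\delta$, and:
\[
\xi(\lambda z)=\delta\,\partial\psi_\pm(z)+O(\delta^{3/2})\quad\text{for }z\in\Omega^\delta_\pm.
\]
The part of the base which lies between the two fronts has measure $O(\delta\lambda^d)$. So the other two terms on the right-hand side of \eqref{main} verify:
\[
\int_{\{t=0\}}\varrho\,dx=O(\delta\lambda^{d+1})=o(\delta^2\lambda^d),\qquad\|f\|_{L^2}^2=O(\delta^4\lambda^{d-1})=o(\delta^2\lambda^d).
\]
In \eqref{main}, keep only the term $|\xi_+|^2$ on the left, and let $t$ tend to the top of the cone. Dividing by $\delta^2\lambda^d$ and letting $\delta\to0$, we obtain \eqref{linest}. The constant is that of \eqref{main}, so it does not depend on $R$ or $\psi_\pm$.\qed

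\section{$BV$ solutions \& gas dynamics}\label{secbv}
\subsection{Proof of Theorem \ref{thmbv}}
By Corollary \ref{holder}, it is enough to show that $\phi\in\weak(\cone)$, for a partition which makes $\phi$ $\eps$-close to $\bar\phi$. We use the chain rule and the trace theorems for $BV$ functions \cite[Theorems 3.96, 3.77, 3.87]{AFP}.

\step{Step 1: The entropy inequalities.}
Let $X\in\Gamma(P)$ almost everywhere in an open set. We have:
\[
\frac{\partial T_X^\mu}{\partial P_\nu}=(X\cdot P)\,g_P^{\mu\nu}+X^\nu A^\mu-X^\mu A^\nu,
\]
and the measure $\partial_\mu P_\nu$ is symmetric. So the diffuse part of $\dv T_X(P)$ is $X\cdot P$ times that of $\dv A(P)$, and it vanishes. At a jump, oriented so as to be admissible, the jump conditions give:
\[
N\cdot[T_X]=(X\cdot N)\bigl(A(P_-)\cdot[P]-[L]\bigr)=-(X\cdot N)\,L(P_+|P_-).
\]
This is non-positive, since $X\in\overline{\Gamma(P_-)}$ and $N\in\overline{\Gamma^*(P_-)}$. Thus $\phi$ is entropic in $\cone$.

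\step{Step 2: The front.}
For small $\eps$, the two alternatives in \eqref{alt} exclude each other. Let $\chi$ be the indicator function of the first one. Where $|r|>\eps$, it is locally constant. On a fixed neighborhood of $\bar\Sigma\cap K$, it is a Lipschitz function of:
\[
\frac{(P-\bar P_-)\cdot(\bar P_+-\bar P_-)}{|\bar P_+-\bar P_-|^2},
\]
because this quantity is within $O(\eps)$ of $0$ or $1$. Hence $\chi\in BV(\cone)$.

Let $N$ be the inner normal to $\{\chi=1\}$. At $\Haus$-almost every point of the reduced boundary of this set, $P$ has a jump $(P_-,P_+,N)$ with $|P_\pm-\bar P_\pm|\leq\eps$. As in the proof of Proposition \ref{front}, $N=\pm\bar N+O(\eps)$, so that $g_{P_+}(N,N)<0$. The reversed jump $(P_+,P_-,-N)$ is then not admissible. Therefore $N\in\overline{\Gamma^*(P_-)}$, and $N=\bar N+O(\eps)$.

Consequently, near each point, $\chi$ is non-decreasing along an open cone of directions. It thus agrees almost everywhere with a constant, or with the indicator function of a Lipschitz epigraph. Let $\Omega_+$ and $\Omega_-$ be the sets of points near which $\chi=1$ and $\chi=0$ almost everywhere, and let $\Sigma$ be the rest of $\cone$. The traces required in Definition \ref{weakclass} are the $BV$ traces, and $\eps$-closeness is \eqref{alt}.\qed

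\subsection{Proof of Corollary \ref{gas}}
\subsubsection{Potential flow}
Write $P=(P_0,v)$, and define $\rho$ by $h(\rho)=-P_0-\frac12|v|^2$. With $L=p(\rho)$, we find:
\[
A=-(\rho,\rho v),\qquad g_P(\xi,\xi)=\frac\rho{c^2}\Bigl((\xi_0+v\cdot\xi')^2-c^2|\xi'|^2\Bigr).
\]
So $\Gamma(P)$ consists of the positive multiples of the vectors $(1,b)$ with $|b-v|<c$.

No jump has $N=\pm dt$. So we can write $N$ as a positive multiple of $(s,-n)$, with $|n|=1$. Let $w_\pm=s-v_\pm\cdot n$. The jump conditions say that the tangential velocity $v_{\tan}$ is continuous, and that:
\[
\rho_+w_+=\rho_-w_-=:j,\qquad[P]=[w]\,(s,-n),\qquad\bigl[h+\tfrac12w^2\bigr]=0.
\]
In particular $\rho_+\neq\rho_-$. The Lax conditions are $w_->c_-$ and $|w_+|<c_+$, and they imply $j>0$. Since $[w]=-j[\rho]/(\rho_+\rho_-)$ and $[A]=-[\rho](1,v_{\tan}+sn)$, the vector $W$ is then a positive multiple of $(1,v_{\tan}+sn)$. As $|v_{\tan}+sn-v_+|=w_+<c_+$, it belongs to $\Gamma(P_+)$. Thus every Lax shock is uniformly stable.

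Assume now that $(\rho c)'>0$. The last jump condition reads:
\[
\int_{\rho_-}^{\rho_+}\frac{\rho^2c^2-j^2}{\rho^3}\,d\rho=0.
\]
So $|j|=\rho_*c(\rho_*)$ for some $\rho_*$ strictly between $\rho_-$ and $\rho_+$. The condition $N\in\overline{\Gamma^*(P_-)}$ means $w_-\geq c_-$. It is therefore equivalent to $j>0$ and $\rho_+>\rho_-$, that is, to the jump being compressive. In this case both Lax inequalities hold, and:
\[
L(P_+|P_-)=\Bigl[p+\frac{j^2}\rho\Bigr]=\int_{\rho_-}^{\rho_+}(\rho-\rho_*)\,\frac{\rho^2c^2-j^2}{\rho^3}\,d\rho>0.
\]
So the jump is admissible.

\subsubsection{Relativistic potential flow}
Here $L=p(h)$, where $h=(P_0^2-|P'|^2)^{1/2}$ and $P_0<0$. We assume $p'>0$, and the sound speed is given by $c^2=p'/(hp'')$. With $k=p'(h)/h>0$, we have $A=k(P_0,-P')$. The cone $\Gamma(P)$ consists of the future vectors whose speed relative to the fluid is less than $c$. The fluid velocity is $P'/|P_0|$.

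Consider a Lax shock. As $g_+(N,N)<0$ and $c\leq1$, the front moves slower than light. By a Lorentz transformation, we may assume that $N$ is a positive multiple of $dx_1$, and that $P_\pm=(P_0,P_{1,\pm},0,\dots,0)$. The upstream Lax condition gives $P_{1,-}>0$. The product $kP_1$ is continuous, so $[k]$ and $[P_1]$ have opposite signs. Hence $W$ is a positive multiple of $(P_0[k]/[P_1],0,\dots,0)$, and so of $(1,0,\dots,0)$. The condition $g_+(N,N)<0$ says that the downstream flow is subsonic in this frame. This means that $W\in\Gamma(P_+)$.\qed

\appendix
\section{Not every Lax shock is uniformly stable}\label{app}
The following example shows that Theorem \ref{thmnec} is not empty. Let $d=2$, and:
\[
L(P)=\tfrac12P_0^2-w(P_1)-\tfrac12P_2^2-k(P_1)P_2.
\]
Choose $w$ and two values $P_{1,\pm}$ such that $0<w''_-<s^2<w''_+$, where $s=([w']/[P_1])^{1/2}$. Let $P_{2,\pm}=0$ and $[P_0]=-s[P_1]$, and choose $k$ with $k'(P_{1,\pm})=0$. Then $g_\pm=\operatorname{diag}(1,-w''_\pm,-1)$, and we take for $\U$ a small neighborhood of the two states.

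These states form a Lax shock, with $N$ a positive multiple of $(s,-1,0)$. The vector $W$ is a positive multiple of $(s,s^2,[k]/[P_1])$. So the shock is uniformly stable if and only if:
\[
\Bigl(\frac{[k]}{[P_1]}\Bigr)^2<s^2\Bigl(1-\frac{s^2}{w''_+}\Bigr).
\]
Neither the Lax conditions nor the driving force depend on $k$. By Theorems \ref{thmsuff} and \ref{thmnec}, this inequality is the exact threshold for $L^2$-stability.

\end{document}
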